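\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{mainprob}[maintheorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\sG}{\mathscr G}
\newcommand{\sU}{\mathscr U}
\newcommand{\bH}{\mathbf H}
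\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Av}{\mathbb E}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{Solidity and Strong Solidity for Lattices in Products of Rank One Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a product of any finite number of isometry groups of real or complex hyperbolic spaces. We show that $L(\Gamma)$ is solid if and only if $\Gamma$ does not contain $\Z\times\F_2$. When all the spaces are real, the same condition is equivalent to strong solidity.

In particular, $L(\mathrm{PSL}_2(\mathcal O_K))$ is strongly solid for every number field $K$, and every irreducible lattice in $\mathrm{PU}(2,1)^k$ has a solid group factor. Thus, for every $k$, some group with a strongly solid factor is measure equivalent to a product of $k$ nonabelian free groups.
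\end{abstract}

\maketitle

\section{Introduction}

Solidity originates in the work of Ozawa \cite{Oz04}. A finite von Neumann algebra is \emph{solid} if each of its diffuse subalgebras has an amenable relative commutant. Ozawa obtained this property for $L(\Gamma)$ when $\Gamma$ is bi-exact, that is, when $\Gamma\times\Gamma$ acts amenably on $\ell^\infty(\Gamma)/c_0(\Gamma)$; see \cite[Chapter 15]{BO08}. Ozawa and Popa \cite{OP10} then found that free group factors are \emph{strongly solid}: the normalizer of each diffuse amenable subalgebra generates an amenable algebra. The same holds for lattices in $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$ \cite{Si11} and for hyperbolic groups \cite{CS13}.

A subgroup $\Z\times\F_2$ rules out both properties. For Coxeter groups nothing else does \cite{BGO25}, and it is natural to ask the same about lattices.

\begin{mainprob}\label{prob}
Let $\Gamma$ be a lattice in a product of simple Lie groups of rank one, and suppose that $\Gamma$ does not contain $\Z\times\F_2$. Is $L(\Gamma)$ solid? Is it strongly solid?
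\end{mainprob}

With two or more factors, such a lattice is measure equivalent to a product of nonamenable groups. By Sako's theorem \cite{Sa09} it is never bi-exact. Popa and Vaes \cite{PV14} showed that $L(\Gamma)$ has no Cartan subalgebra, and Drimbe, Hoff and Ioana \cite{DHI19} showed that it is prime when $\Gamma$ is irreducible and icc. Both results concern regular subalgebras of $L(\Gamma)$, whereas Problem \ref{prob} concerns all subalgebras. Solidity in higher rank is discussed for $\mathrm{SL}_3(\Z)$ in \cite{BIP21,BR21}, and R\u adulescu \cite{Ra15} has studied a relative Akemann--Ostrand property for $\mathrm{PGL}_2(\Z[1/p])$. Very recently Wang \cite{Wa26} constructed groups that are not bi-exact and have solid factors. His groups have infinite abelian normal subgroups, so their factors are not strongly solid.

Our approach comes from the upgrading arguments for boundary pieces developed in \cite{DKE24,KEY26}, and shares its starting point with the proof by Chifan, Toyosawa and Yang \cite{CTY26} that finitely generated relatively hyperbolic exact groups are relatively bi-exact. They start from bi-exactness relative to a boundary piece that is too large and is not generated by subgroups. They filter this piece by sets with a separation property: two sets of the same level coincide, or meet in a set of lower level. Each level is then governed by stabilizers. With a similar filtration as one step, we solve Problem \ref{prob} in the following cases.

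\begin{maintheorem}\label{main}
Let $G=G_1\times\dots\times G_k$, where each $G_v$ is the identity component of the isometry group of a real or complex hyperbolic space of real dimension at least two. Let $\Gamma<G$ be a lattice.
\begin{enumerate}
\item $L(\Gamma)$ is solid if and only if $\Gamma$ has no subgroup isomorphic to $\Z\times\F_2$.
\item If all the hyperbolic spaces are real, these conditions are also equivalent to strong solidity of $L(\Gamma)$.
\end{enumerate}
\end{maintheorem}

There is no restriction on $k$, and $\Gamma$ need not be cocompact. For us, the large boundary piece is generated by the subsets of $\Gamma$ that are bounded in some $G_v$. A vector at infinity over this piece determines a measure on the product $L$ of the factors in which it is bounded. We filter $L$ by linear subspaces of the algebra spanned by $\Ad(L)$. A quantitative separation property (Theorem \ref{separation}) and an estimate for stabilizers show that vectors near the top of the spectrum of certain averaging operators do not concentrate near any proper subspace.

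At this point the resemblance to \cite{CTY26} ends, since amenability of the whole boundary action is false. On what remains we prove a uniform spectral gap instead (Proposition \ref{top}). We regard a matrix coefficient of $\Gamma\times\Gamma$ as a matrix on $\ell^2(\Gamma)$, and we bound one of its Schatten norms by smoothing convolution powers on $L$. To treat normalizers, we run the argument on two copies of $\Gamma$ at once.

Several further ideas are borrowed. Escape from subgroups by Liouville's inequality, followed by flattening, is the method of Bourgain and Gamburd \cite{BG08}, as developed in \cite{BdS16,BISG17}. Estimating an operator through a trace goes back to Sarnak and Xue \cite{SX91}. The way we obtain non-concentration from spectral information is close in spirit to \cite{BL14}.

Theorem \ref{main} follows by induction from a localization result, which also applies when $\Gamma$ contains $\Z\times\F_2$.

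\begin{maintheorem}\label{local}
Let $\bH$ be an adjoint $\Q$-simple group such that $\bH(\R)^\circ$ is the product of a compact group and a group $G$ as in Theorem \ref{main}. Let $\Gamma<\bH(\Q)\cap\bH(\R)^\circ$ be discrete, let $p\in L(\Gamma)$ be a nonzero projection, and let $\sA\subseteq pL(\Gamma)p$ be diffuse and amenable. Let $\sP$ be the relative commutant of $\sA$ or, if all the hyperbolic spaces are real, the algebra generated by its normalizer. If $\sP$ has no amenable direct summand, then $\sP\prec L(\Gamma\cap\bH')$ for a proper $\Q$-subgroup $\bH'<\bH$.
\end{maintheorem}

The group theoretic condition in Theorem \ref{main} is easy to check in the following examples.

\begin{maincor}\label{examples}
Every irreducible lattice in $\mathrm{PSL}_2(\R)^r\times\mathrm{PSL}_2(\C)^s$ has a strongly solid group factor. This includes $\mathrm{PSL}_2(\mathcal O_K)$ for every number field $K$. Every irreducible lattice in $\mathrm{PU}(2,1)^k$ has a solid group factor.
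\end{maincor}

For these groups every nonamenable subfactor of $L(\Gamma)$ is prime, which strengthens \cite[Theorem A]{DHI19}. If $K$ is totally real of degree $k$, then $\mathrm{PSL}_2(\mathcal O_K)$ and $\F_2^k$ are lattices in the same group. This gives our last statement.

\begin{maincor}
For every $k\geq2$ there is a finitely presented group that is measure equivalent to $\F_2^k$ and has a strongly solid group factor. Hence strong solidity does not imply bi-exactness and is not a measure equivalence invariant.
\end{maincor}

\section{Preliminaries on Products of Rank One Groups}

\subsection{The setting}\label{setting}
Fix a nontrivial connected adjoint $\Q$-simple group $\bH$. Assume that $\bH(\R)^\circ$ is the product of a compact group and $G=\prod_{v\in S}G_v$, where $G_v=\mathrm{Isom}(X_v)^\circ$ and $X_v$ is a real or complex hyperbolic space. Base points are denoted by $o$, and products of metric spaces carry the maximum metric.

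Let $\Gamma$ be a group with a homomorphism to $\bH(\Q)\cap\bH(\R)^\circ$ that has finite kernel and discrete image. The finite kernel is allowed in order to cover matrix amplifications. We write $t_v$ for the image of $t\in\Gamma$ in $G_v$, and $\Gamma_{\bH'}$ for the preimage of a $\Q$-subgroup $\bH'$. A subgroup of $\Gamma$, or of $\Gamma\times\Gamma$, is called \emph{dense} if its image is Zariski dense in $\bH$, respectively in $\bH\times\bH$. We put $\sM=L(\Gamma)$, with trace $\tau$.

\begin{lemma}\label{goursat}
Suppose that $\Sigma<\Gamma\times\Gamma$ is not dense. For $t\in\Gamma$ put $\Sigma_t=\{\gamma:(t\gamma t^{-1},\gamma)\in\Sigma\}$. Then the set of $t$ for which $\Sigma_t$ is dense is finite, and it is invariant under the action $(g,\gamma)t=gt\gamma^{-1}$ of $\Sigma$.
\end{lemma}

\begin{proof}
Along an orbit the groups $\Sigma_t$ are conjugate, which gives invariance. Let $\mathbf S$ be the Zariski closure of the image of $\Sigma$. Suppose that $\Sigma_t$ and $\Sigma_{t'}$ are dense, where $t,t'$ have different images in $\bH$. Then $\mathbf S$ contains the graphs of the conjugations by $t$ and by $t'$. So $\mathbf S\cap(\bH\times1)$ is a normal $\Q$-subgroup of $\bH$ containing $t\gamma t^{-1}t'\gamma^{-1}t'^{-1}$ for every $\gamma\in\bH$. It is nontrivial because $\bH$ has trivial center, and hence it equals $\bH$. Thus $\mathbf S=\bH\times\bH$, a contradiction.
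\end{proof}

The next fact is implicit in the proofs of weak amenability in \cite{DCH85,Co83}.

\begin{lemma}\label{multipliers}
There are positive definite functions $\varphi_n$ on $\Gamma$, with $\varphi_n(1)=1$ and $\varphi_n\to1$ pointwise, each of which is a limit of finitely supported functions in the Herz--Schur norm. In particular, their multipliers map $\sM$ into $C^*_r(\Gamma)$, and $\sM$ has the complete metric approximation property.
\end{lemma}

\begin{proof}
It suffices to find such functions on each $G_v$, with compact supports in place of finite ones. Parametrize the spherical functions $\phi_z$ so that the tempered ones have $z\in i\R$ and $\phi_\varrho=1$. By \cite{DCH85,Co83}, the map $z\mapsto\phi_z$ is locally bounded, hence holomorphic, from the strip $|\mathrm{Re}\,z|<\varrho$ to the Banach space of Herz--Schur multipliers.

Let $\mathfrak A$ be the closure of the compactly supported multipliers. For $f\in C_c^\infty(\R\setminus\{0\})$, the function $\int f(s)\phi_{is}\,ds$ lies in the Fourier algebra, hence in $\mathfrak A$. Therefore $\phi_z\in\mathfrak A$ on the imaginary axis and, by analytic continuation, on the strip. For real and complex hyperbolic spaces, $\phi_z$ is positive definite when $0\leq z<\varrho$ \cite{Ko69}. Let $z\to\varrho$.
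\end{proof}

The following count is the only place where we distinguish real from complex hyperbolic spaces.

\begin{lemma}\label{count}
Fix $R>0$. For $h\in G_v$ and $n\geq1$ put $D_n(h)=\vol\{x\in X_v:d(o,x)\leq n,\ d(hx,x)\leq R\}$. If $m=1$, or if $m=2$ and $X_v$ is real, then
\[\int_{d(ho,o)\leq R}D_n(h)^m\,dh\leq Cn^3.\]
\end{lemma}

\begin{proof}
For $y\in X_v^m$ write $\hat y=(o,y)$. We can partition $B(o,n)^m$ into at most $Cn^3$ Borel classes so that, for $y,y'$ in one class, some $h_0\in G_v$ satisfies $d(h_0\hat y,\hat y')\leq C_0$. For $m=1$ use shells of width one. For $m=2$, let $c_1,c_2,c_3$ be the rays from the center of a fixed ideal triangle to its vertices. Triangles are thin, and all ideal triangles in a real hyperbolic space are congruent. So $\hat y$ is at bounded distance from an isometric image of $(c_1(n_1),c_2(n_2),c_3(n_3))$, for some integers $0\leq n_i\leq Cn$. Sort $y$ by these integers and by the orientation of the isometry.

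Let $w_R(y,y')$ be the Haar measure of $\{h:d(h\hat y,\hat y')\leq R\}$. The integral in the statement is $\int_{B(o,n)^m}w_R(y,y)\,dy$. Translation by $h_0$ gives $w_R(y,y)\leq w_{R+C_0}(y,y')$ for every $y'$ in the class of $y$. Fubini's theorem gives $\int w_{R+C_0}(y,y')\,dy'\leq C$. Hence $w_R(y,y)$ is at most $C$ divided by the volume of the class of $y$, and each class contributes at most $C$.
\end{proof}

\subsection{Smoothing of convolution powers}
Let $L$ be the product of some of the $G_v$, and let $\sE$ be the real span of $\Ad(L)$ in $\mathrm{End}(\mathrm{Lie}\,L)$, with a Euclidean norm. For a subspace $V\subseteq\sE$ put
\[Z(V,r)=\{h\in L:\dist(\Ad h,V)\leq r\}.\]

\begin{defn}
A compactly supported finite measure $\kappa$ on $L$ is \emph{$\alpha$-regular} if there is $C$ such that $\kappa(Z(V,r))\leq Cr^\alpha$ for all $r>0$ and all proper subspaces $V$. If $L$ is trivial, every finite measure is regarded as $\alpha$-regular.
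\end{defn}

Give each $G_v$ a left invariant Riemannian metric. Let $d=\dim L$, let $|A|$ denote Haar measure, let $N(A,\delta)$ be the $\delta$-covering number, and let $\psi_\delta$ be the $L^1$-normalized indicator of $B(1,\delta)$. We quote three results. In them, $U$ is a sufficiently small neighborhood of $1$.

\begin{thm}\label{quoted}\leavevmode
\begin{enumerate}
\item \emph{(Product theorem of He and de Saxc\'e \cite{HdS21}.)} For every $\beta>0$ there is $\varepsilon_0>0$ such that the following holds for small $\delta$. Let $A\subseteq U$ satisfy $N(A,\delta)\leq\delta^{\beta-d}$. Suppose that its projection $A_v$ to each simple factor satisfies $N(A_v,r)\geq\delta^{\varepsilon_0}r^{-\beta}$ for all $r\geq\delta$. Suppose also that $A$ is not in the $\delta^{\varepsilon_0}$-neighborhood of a proper closed connected subgroup. Then $N(AAA,\delta)\geq\delta^{-\varepsilon_0}N(A,\delta)$.
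\item \emph{(Balog--Szemer\'edi--Gowers theorem \cite[Theorem 6.10]{Ta08}.)} Let $K\geq2$, and let $A,B\subseteq U$ be unions of $\delta$-balls with $K^{-1}\leq|A|/|B|\leq K$ and $\|1_A*1_B\|_2^2\geq|A|^3/K$. Then there are $x\in L$ and a symmetric set $H$ such that $HH$ is covered by $K^{O(1)}$ left translates of $H$, and both $N(H,\delta)$ and $N(A,\delta)$ are at most $K^{O(1)}N(A\cap xH,\delta)$.
\item \emph{(Mixing inequality \cite[Theorem 5.1]{BISG17}.)} For compact $B\subseteq G_v$ there are $C,c>0$ such that $\|f*F\|_2\leq C(\|\psi'_\delta*F\|_2+\delta)^c$ for all unit vectors $f\in L^2(G_v)$, $F\in L^2(B)$ and all $0<\delta<1$. Here $\psi'_\delta$ is the normalized indicator of the $\delta$-ball about $1$ for the Hilbert--Schmidt norm in the adjoint representation.
\end{enumerate}
\end{thm}

Write $\check\kappa$ for the image of $\kappa$ under inversion.

\begin{prop}\label{smoothing}
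For every $\alpha>0$ there are $W\geq1$ and a neighborhood $U_0$ of $1$ in $L$ with the following property. If $\kappa$ is an $\alpha$-regular probability measure whose support $Y$ satisfies $YY^{-1}\subseteq U_0$, then $(\kappa*\check\kappa)^{*W}$ has a bounded density.
\end{prop}

\begin{proof}
We may assume $L\neq1$. The number $W$ found below depends only on $\alpha$ and $L$. We take $U_0$ so small that all the measures and sets formed from these convolution powers stay in $U$. The letter $C$ denotes constants that may depend on $\kappa$.

A proper closed connected subgroup $L'<L$ spans a proper subspace of $\sE$. Otherwise $\mathrm{Lie}\,L'$ would be $\sE$-invariant, hence an ideal, and $\sE$ would act by scalars on the complementary ideal. Also, each convolution power $\nu$ of $\kappa*\check\kappa$ is $\alpha$-regular, being an average of right translates of $\kappa$ by a bounded set. Consequently,
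\begin{equation}\label{cosets}
\nu\{h:d(h,xL')\leq r\}\leq Cr^\alpha,
\end{equation}
uniformly in $L'$, in $r>0$, and in $x$ ranging over a bounded set.

\smallskip
\noindent\textbf{Claim.} For every $a>0$ there is $\varepsilon=\varepsilon(a,\alpha)>0$ such that, for such $\nu$ and for small $\delta$, the inequality $\|\nu*\psi_\delta\|_2\geq\delta^{-a}$ implies $\|\nu*\nu*\psi_\delta\|_2\leq\delta^\varepsilon\|\nu*\psi_\delta\|_2$.
\smallskip

We follow \cite[Lemma 2.5]{BdS16}. Suppose the conclusion fails, and let $\lesssim$ and $\approx$ denote comparison up to factors $\delta^{-O(\varepsilon)}$. Put $F=\nu*\psi_{C\delta}$. Then $\|F\|_2\approx\|\nu*\psi_\delta\|_2$ and $\nu*\nu*\psi_\delta\leq C\,F*F$, so $\|F*F\|_2\gtrsim\|F\|_2$.

Choose a maximal $\delta$-separated set. Let $A_i$ be the union of the balls $B(x,\delta)$, with $x$ in this set, for which $\delta^{-d}\nu(B(x,(C+1)\delta))\in[2^i,2^{i+1})$. Up to a constant factor, $F$ is at most $1_U+\sum_i2^i1_{A_i}$, where $0\leq i\leq O(\log(1/\delta))$. We have
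\[2^i|A_i|\lesssim1,\qquad 2^i|A_i|^{1/2}\lesssim\|F\|_2.\]
The term $1_U$ contributes $O(1)$ to $\|F*F\|_2$. So for some $i,j$ we have $2^{i+j}\|1_{A_i}*1_{A_j}\|_2\gtrsim\|F\|_2$. Young's inequality bounds this norm by both $|A_i||A_j|^{1/2}$ and $|A_i|^{1/2}|A_j|$. It follows that
\[2^i|A_i|\approx1,\qquad |A_i|\approx|A_j|\approx\|F\|_2^{-2}\lesssim\delta^{2a},\qquad\|1_{A_i}*1_{A_j}\|_2^2\gtrsim|A_i|^3.\]

Take $x,H$ from Theorem \ref{quoted}(2), choose $y\in A_i\cap xH$, and put $A=y^{-1}(A_i\cap xH)\subseteq HH$. Then
\[N(AAA,\delta)\lesssim N(A,\delta)\approx N(A_i,\delta)\lesssim\delta^{2a-d}.\]
By the definition of $A_i$, a $C\delta$-neighborhood of $yA$ has $\nu$-measure $\gtrsim1$. Applying \eqref{cosets} to the kernel of $L\to G_v$ gives $N(A_v,r)\gtrsim r^{-\alpha}$ for $r\geq\delta$. Let $\varepsilon_0$ correspond to $\beta=\min(a,\alpha)$. If $\varepsilon$ is small compared with $\alpha\varepsilon_0$, then \eqref{cosets} also keeps $A$ out of the $\delta^{\varepsilon_0}$-neighborhood of every $L'$. For small $\varepsilon$ this contradicts Theorem \ref{quoted}(1), and the Claim follows.

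\smallskip
The norm $\|\nu*\psi_\delta\|_2$ is at most $C\delta^{-d/2}$, and it does not increase when $\nu$ is replaced by $\nu*\nu$. Applying the Claim $J=\lceil d/\varepsilon\rceil$ times, we find that $\nu=(\kappa*\check\kappa)^{*2^J}$ satisfies
\begin{equation}\label{flat}
\|\nu*\psi_\delta\|_2\leq\delta^{-a}\quad\text{for all small }\delta.
\end{equation}

Next, there is $c_0=c_0(L)>0$ such that
\begin{equation}\label{mix}
\|f*F-f*\psi_\delta*F\|_2\leq C\delta^{c_0}\|f\|_2\|F\|_2\qquad(f,F\in L^2(U)).
\end{equation}
For simple $L$, apply Theorem \ref{quoted}(3) at scale $\sqrt\delta$ to the normalization of $F-\psi_\delta*F$, and use $\|\psi'_{\sqrt\delta}-\psi'_{\sqrt\delta}*\psi_\delta\|_1=O(\sqrt\delta)$. For a product, telescope over the factors of $\psi_\delta$. In the term belonging to $G_v$, fix the other coordinates of $f$, apply the simple case on each coset of $G_v$, and integrate over those coordinates.

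Put $Q=\psi_\delta-\psi_{\delta/2}$ and $\delta_1=\delta^{d+3}$. Then $\|Q-\psi_{\delta_1}*Q*\psi_{\delta_1}\|_2\leq C(\delta_1/\delta)^{1/2}\delta^{-d/2}=C\delta$. Apply \eqref{mix} with $f=\nu*\psi_{\delta_1}$ and $F=\psi_{\delta_1}*\nu$. By \eqref{flat} and the symmetry of $\nu$,
\[\|\nu*Q*\nu\|_2\leq C\delta+C\delta^{c_0-2a(d+3)}.\]
Choose $a=c_0/(4d+12)$. These bounds are then summable over dyadic $\delta$, so $\nu*\psi_\delta*\nu$ converges in $L^2$ along dyadic $\delta$. Its weak limit is $\nu*\nu$. Thus $\nu*\nu\in L^2(L)$, the measure $\nu^{*4}$ has a bounded density, and $W=2^{J+2}$ works.
\end{proof}

\section{A Spectral Gap at Infinity}

Fix $m\in\{1,2\}$. \emph{If $m=2$, assume that every $X_v$ is real.} The case $m=1$ will be used for commutants and the case $m=2$ for normalizers. Put $\Theta=\Gamma^m$ and $\Lambda=\Theta\times\Theta$. The action $(g,\gamma)t=gt\gamma^{-1}$ gives a representation $\pi$ of $\Lambda$ on $\ell^2(\Theta)$. For $j\leq m$, let $\mathrm{pr}_j\colon\Lambda\to\Gamma\times\Gamma$ record the $j$-th coordinates of $g$ and $\gamma$.

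\subsection{Boundary pieces and admissible elements}
Fix an ultrafilter $\omega$ on some index set. Let $\sH\subseteq\ell^2(\Theta)^\omega$ consist of the vectors annihilated by the indicator of $\{t:t^{(j)}=t_0\}$, for all $j\leq m$ and $t_0\in\Gamma$. Both $\Lambda$ and $\ell^\infty(\Theta)$ act on $\sH$.

For $j\leq m$ and $v\in S$, consider the boundary piece generated by the sets on which $t^{(j)}_v$ is bounded. The supremum of their indicators is a projection on $\sH$. These projections commute with each other, with $\ell^\infty(\Theta)$ and with $\pi(\Lambda)$. They split $\sH$ into invariant subspaces $\sH_{\mathbf s}$, where $\mathbf s=(S_j)_{j\leq m}$ and $S_j\subseteq S$ is the set of factors in which the $j$-th coordinate is bounded.

Fix $\mathbf s$. Put $L_j=\prod_{v\in S_j}G_v$ and $L_b=\prod_jL_j$, and write $G^m=L_b\times L_u$. Let $t_b,t_u$ be the corresponding components of $t\in\Theta$. Through $t\mapsto t_b$, the algebra $C_0(L_b)$ acts nondegenerately on $\sH_{\mathbf s}$. The resulting spectral measure $\mathsf P$ commutes with $\ell^\infty(\Theta)$ and satisfies
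\[\pi(s)\mathsf P(Y)\pi(s)^*=\mathsf P(sY),\qquad\text{where }(g,\gamma)Y=g_bY\gamma_b^{-1}.\]
For $\xi\in\sH_{\mathbf s}$ let $\kappa_\xi=\langle\mathsf P(\cdot)\xi,\xi\rangle$, and let $\kappa^j_\xi$ be its marginal on $L_j$.

The next lemma is the form in which we use bi-exactness relative to these boundary pieces. Let $\tilde\pi(g,\gamma)=\pi(g,\gamma)\otimes\lambda(g_u,\gamma_u)$, acting on $\ell^2(\Theta)\otimes L^2(L_u\times L_u)$ and on its ultrapower.

\begin{lemma}\label{marker}
For every finite $F\subseteq\Lambda$ and $\varepsilon>0$, there are a symmetric compact set $K\subseteq L_u$ and an isometry $\iota\colon\ell^2(\Theta)\to\ell^2(\Theta)\otimes L^2(L_u\times L_u)$ such that:
\begin{enumerate}
\item $\|\tilde\pi(s)\iota\xi-\iota\pi(s)\xi\|\leq\varepsilon\|\xi\|$ for $s\in F$ and $\xi\in\sH_{\mathbf s}$;
\item for every $s=(g,\gamma)$ we have $\iota^*\tilde\pi(s)\iota=\pi(s)f_s$, where $f_s\in\ell^\infty(\Theta)$ is a contraction that vanishes unless $g_u,\gamma_u\in K$.
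\end{enumerate}
\end{lemma}

\begin{proof}
The action $G_v\curvearrowright\partial X_v$ is amenable. So there is a continuous field of unit vectors $\zeta(x)\in L^2(G_v)$, $x\in\partial X_v$, supported in one compact set, with $\sup_x\|\lambda(g)\zeta(x)-\zeta(gx)\|$ as small as we wish for $g$ in a given finite set. For $h\in G_v$ let $h^+$ be the endpoint of a ray from $o$ through $ho$. For fixed $g,\gamma$, the visual distance from $(gh\gamma^{-1})^+$ to $gh^+$ tends to zero as $h\to\infty$. Define $\iota\delta_t$ to be the tensor product of $\delta_t$ with the vectors $\zeta(h^+)\otimes\zeta((h^{-1})^+)$, where $h$ runs over the components of $t_u$. On $\sH_{\mathbf s}$ all these components tend to infinity, which gives (1). The common compact support gives (2).
\end{proof}

Let $\sX=\bigsqcup_{\bH'}\Gamma/\Gamma_{\bH'}$, the union being over all proper $\Q$-subgroups of $\bH$. Put $\sN=\ell^\infty(\sX)\rtimes\Gamma\supseteq\sM$. We write $\Av_i$ for the average over a finite index set, and $\bar x$ for the element whose Fourier coefficients are the conjugates of those of $x$.

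\begin{defn}
A finite family of contractions $x_i\in\sM$ has \emph{relative gap $\rho$} if $\|\Av_i\,\sigma(x_i)c_i\|\leq\rho$ for every normal representation $\sigma$ of $\sN$ and all contractions $c_i\in\sigma(\sN)'$.

Suppose the family lies in $\C[\Gamma]$, is closed under adjoints (with multiplicities), and has relative gap $1/2$. Put $y_i=x_i$ if $m=1$, and $y_i=x_i\otimes\bar x_i$ if $m=2$. We then call $T=\Av_i\,y_i\otimes\bar y_i\in\C[\Lambda]$ \emph{admissible}.
\end{defn}

An admissible $T$ is self-adjoint. Also $\pi(T)\xi=\Av_i\,y_i\xi y_i^*$, so $\|\pi(T)\|\leq1$. The next lemma is our counterpart of the amenability of stabilizer actions in \cite{CTY26}.

\begin{lemma}\label{stabilizer}
Let $T$ be admissible. Then $\|\lambda_\Lambda(T)\|\leq1/2$. If $\Sigma<\Gamma\times\Gamma$ is not dense, $j\leq m$ and $N\geq1$, then the restriction of the function $T^N$ to $\mathrm{pr}_j^{-1}(\Sigma)$ acts on $\sH$ with norm at most $2^{-N}$.
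\end{lemma}

\begin{proof}
The family $(\bar x_i)$ also has relative gap $1/2$, so we may take $j=1$. Let $\Delta<\Gamma$ be a subgroup that is not dense, embedded diagonally in $\Gamma\times\Gamma$. Then
\[\ell^2((\Gamma\times\Gamma)/\Delta)=\ell^2(\Gamma/\Delta)\otimes\ell^2(\Gamma)\]
is the standard bimodule of $\ell^\infty(\Gamma/\Delta)\rtimes\Gamma$. There is an equivariant map $\Gamma/\Delta\to\sX$. So the left action of $\sM$ extends to a normal representation of $\sN$ that commutes with the right action. Hence $T$ has norm at most $1/2$ on $\ell^2((\Gamma\times\Gamma)/\Delta)\otimes\mathcal K$ for every $L(\Gamma^{m-1})$-bimodule $\mathcal K$. Taking $\Delta=1$ and $\mathcal K$ coarse proves the first assertion.

Let $F_0$ be the finite set from Lemma \ref{goursat}, and put $\tilde\Sigma=\mathrm{pr}_1^{-1}(\Sigma)$. Vectors in $\sH$ have representatives in the $\tilde\Sigma$-invariant space $\ell^2(\Gamma\setminus F_0)\otimes\ell^2(\Gamma^{m-1})$. Inducing this representation to $\Lambda$ gives a direct sum of representations of the above form, with $\Delta=\Sigma_t$ and $t\notin F_0$. The operator in the statement is a compression of $T^N$ in the induced representation.
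\end{proof}

\subsection{The filtration by linear subspaces}
Fix $j$ with $L_j\neq1$, and let $\sE$ be the algebra associated with $L=L_j$. The group $\Gamma\times\Gamma$ acts on $\sE$ by $(g,\gamma)X=\Ad(g)X\Ad(\gamma)^{-1}$. The ideal $\mathrm{Lie}\,L_j$ of $\mathrm{Lie}\,\bH(\R)$ is defined over a real number field $\mathbb K$, and so is $\sE$. In a suitable basis this action is therefore given by matrices over $\mathbb K$.

Here is the separation property. Outside a subgroup that is not dense, short elements move a tube so that it meets its translate in a tube of lower dimension.

\begin{thm}\label{separation}
Let $F\ni1$ be a finite symmetric subset of $\Gamma\times\Gamma$, and let $\Omega\subseteq L_j$ be compact. There are $b,N_0>0$ with the following property. Let $N\geq N_0$ and $0<r\leq e^{-N}$, let $0\neq V\subsetneq\sE$, and put $Z=Z(V,r)\cap\Omega$. Then there is a subgroup $\Sigma<\Gamma\times\Gamma$ that is not dense, such that for every $s\in F^{2N}\setminus\Sigma$,
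\[Z\cap s^{-1}Z\subseteq Z(V',e^{bN}r)\quad\text{for some subspace }V'\subsetneq V.\]
\end{thm}

\begin{proof}
We may assume $Z\neq\emptyset$. The letter $c$ denotes constants depending only on $F$ and $\sE$. For $B\in\mathrm{End}(\sE)$ put $\theta(B)=\max\{\dist(BX,V):X\in V,\ \|X\|=1\}$. This is a seminorm, and
\begin{equation}\label{leibniz}
\theta(BB')\leq\theta(B)\|B'\|+\|B\|\theta(B').
\end{equation}
Let $b_0$ be a large constant, let $F'=\{s\in F^{2N}:\theta(s)\leq e^{-b_0N}\}$, and let $\Sigma=\langle F'\rangle$.

The span $\mathfrak B$ of $\Sigma$ in $\mathrm{End}(\sE)$ is the unital algebra generated by $F'$. The spans of the words in $F'$ of length at most $l$ increase strictly with $l$ until they stabilize. So $\mathfrak B$ has a basis $B_1,\dots,B_q$ consisting of words of length at most $(\dim\sE)^2$. By \eqref{leibniz}, $\theta(B_i)\leq e^{(c-b_0)N}$.

Choose a nonzero $q\times q$ minor of the matrix of coordinates of the $B_i$. It lies in $\mathbb K$, and its denominator and all its conjugates are bounded by $e^{cN}$. Taking the norm to $\Q$ shows that its absolute value is at least $e^{-cN}$. By Cramer's rule, an element of $\mathfrak B$ of norm one has coefficients at most $e^{cN}$ in this basis. Thus, if $b_0$ is large enough,
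\begin{equation}\label{almost}
\theta(B)\leq e^{-N}\|B\|\qquad(B\in\mathfrak B).
\end{equation}

Suppose that $\Sigma$ is dense. Linear relations pass to the Zariski closure, so $\mathfrak B$ contains right multiplication by every element of $\sE$. Choose $h\in Z$ and $X_0\in V$ with $\|X_0-\Ad h\|\leq r$. A unit vector $X\perp V$ can be written as $\Ad(h)X_1$ with $\|X_1\|\leq C_\Omega$. By \eqref{almost},
\[1=\dist(X,V)\leq\|X-X_0X_1\|+\dist(X_0X_1,V)\leq C'_\Omega e^{-N}.\]
This is false for large $N$. So $\Sigma$ is not dense.

Now let $s\in F^{2N}\setminus\Sigma$, so that $\theta(s)>e^{-b_0N}$. Choose a unit vector $w\perp V$ such that the functional $X\mapsto\langle sX,w\rangle$ on $V$ has norm $\theta(s)$, and let $V'$ be its kernel. Let $h\in Z\cap s^{-1}Z$, and let $X$ be the projection of $\Ad h$ to $V$. Then $|\langle sX,w\rangle|\leq(1+\|s\|)r$. Hence $\dist(\Ad h,V')\leq r+(1+\|s\|)e^{b_0N}r\leq e^{(b_0+c)N}r$.
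\end{proof}

We now pass through the levels of the filtration.

\begin{prop}\label{nonconc}
Let $T$ be admissible, and let $\eta\in\sH_{\mathbf s}$ lie in the spectral subspace of $\pi(T)$ for $[3/4,1]$. For every compact $\Omega\subseteq L_j$, the restriction of $\kappa^j_\eta$ to $\Omega$ is $\alpha$-regular for some $\alpha>0$.
\end{prop}

\begin{proof}
Assume $\|\eta\|\leq1$. We show by induction on $l<\dim\sE$ that there are $C_l,\alpha_l>0$ with
\[\kappa^j_\eta(Z(V,r)\cap\Omega)\leq C_lr^{\alpha_l}\qquad(\dim V\leq l,\ r>0).\]
For $l=0$ the set is empty when $r$ is small. Let $\dim V=l\geq1$. Apply Theorem \ref{separation} to a set $F$ containing $\mathrm{pr}_j(\mathrm{supp}\,T)$, with $N\geq N_0$ and $r=e^{-b_1N}$. The constant $b_1\geq1$ is chosen below.

Put $Z=Z(V,r)\cap\Omega$, regarded as a cylinder in $L_b$, and $\zeta=\mathsf P(Z)\eta$. If $s\in\mathrm{supp}\,T^{2N}$ and $\mathrm{pr}_j(s)\notin\Sigma$, the inductive hypothesis gives
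\[|\langle\pi(s)\zeta,\zeta\rangle|\leq\|\mathsf P(Z\cap s^{-1}Z)\eta\|\leq C_{l-1}^{1/2}e^{-\alpha_{l-1}(b_1-b)N/2}.\]
Lemma \ref{stabilizer} controls the sum of the remaining terms of $T^{2N}$. Thus
\[\|\pi(T)^N\zeta\|^2\leq4^{-N}+\|T\|_{\ell^1}^{2N}C_{l-1}^{1/2}e^{-\alpha_{l-1}(b_1-b)N/2}\leq C4^{-N},\]
provided $b_1$ is large in terms of $T$, $b$ and $\alpha_{l-1}$. Write $\eta=\pi(T)^N\eta'$ with $\|\eta'\|\leq(4/3)^N$. Then
\[\kappa^j_\eta(Z)=\langle\zeta,\eta\rangle=\langle\pi(T)^N\zeta,\eta'\rangle\leq C^{1/2}(2/3)^N.\]
The constants do not depend on $V$ or $N$. Monotonicity in $r$ completes the induction, with $\alpha_l=\min(\alpha_{l-1},b_1^{-1}\log(3/2))$.
\end{proof}

\subsection{The top of the filtration}
Call $\xi\in\sH_{\mathbf s}$ \emph{$\alpha$-regular} if every $\kappa^j_\xi$ is $\alpha$-regular. These vectors form a linear subspace, because $\kappa_{\xi+\xi'}\leq2\kappa_\xi+2\kappa_{\xi'}$. This subspace is $\Lambda$-invariant. Denote its closure by $\sH^\alpha_{\mathbf s}$. It is essential that the following bound does not depend on $T$.

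\begin{prop}\label{top}
For every $\alpha>0$ there is $W\geq1$ such that every admissible $T$ acts on $\sH^\alpha_{\mathbf s}$ with norm at most $2^{-1/W}$.
\end{prop}

\begin{proof}
Let $W$ be the largest of the numbers that Proposition \ref{smoothing} gives for the groups $L_j$. Fix $T$ and $\varepsilon>0$, and take $\iota,K$ from Lemma \ref{marker} for $F=\mathrm{supp}\,T$. We will show that
\begin{equation}\label{goal}
\limsup_{N\to\infty}\|\tilde\pi(T)^N\iota\xi\|^{1/N}\leq2^{-1/W}
\end{equation}
for every $\alpha$-regular $\xi$. By the spectral theorem, this gives $|\langle\tilde\pi(T)\iota\xi,\iota\xi\rangle|\leq2^{-1/W}\|\xi\|^2$. Lemma \ref{marker}(1) then gives the proposition on letting $\varepsilon\to0$.

Inequality \eqref{goal} passes to finite sums of vectors. Cutting $\xi$ by $\mathsf P$, we may assume that $\|\xi\|=1$ and that the support $Y$ of $\kappa=\kappa_\xi$ is so small that each marginal of $\mu=(\kappa*\check\kappa)^{*W}$ has a bounded density.

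Let $X$ be the symmetric space of $L_b$, and write $go$ for $g_bo$. Choose $R\geq1$ with $d(ho,o)\leq R$ for all $h\in Y$, and put
\[\Phi(g,\gamma)=\langle\tilde\pi(g,\gamma)\iota\xi,\iota\xi\rangle,\qquad k(x,y)=\kappa\{h:d(hy,x)\leq R\}.\]
By Lemma \ref{marker}(2), $\Phi(g,\gamma)$ vanishes unless $g$ and $\gamma$ lie in $\Theta_K=\{g:g_u\in K\}$. The same lemma shows that, for $s=(g,\gamma)$,
\begin{equation}\label{dominate}
|\Phi(g,\gamma)|^2\leq\kappa(Y\cap s^{-1}Y)\,\kappa(Y\cap sY)\leq k(g^{-1}o,\gamma^{-1}o)\,k(go,\gamma o).
\end{equation}
By discreteness, there is $M_0$ such that every ball of radius $R$ in $X$ contains $go$ for at most $M_0$ elements $g\in\Theta_K$.

Let $B_n=\{g\in\Theta_K:d(o,go)\leq n\}$, a finite symmetric set. Let $\Phi_n$ be the matrix $(\Phi(g,\gamma))_{g,\gamma\in B_n}$, and let $\|\cdot\|_{S_q}$ denote Schatten norms. Expand $\Tr((\Phi_n\Phi_n^*)^W)$, insert \eqref{dominate}, and apply the Cauchy--Schwarz inequality. The two resulting sums are equal, because $B_n=B_n^{-1}$. With $g_{W+1}=g_1$, we get
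\[\|\Phi_n\|_{S_{2W}}^{2W}\leq\sum_{g_i,\gamma_i\in B_n}\ \prod_{i=1}^Wk(g_io,\gamma_io)\,k(g_{i+1}o,\gamma_io).\]
The right side is the expected number of chains $(g_i,\gamma_i)$ satisfying
\[d(h_i\gamma_io,g_io)\leq R,\qquad d(h_i'\gamma_io,g_{i+1}o)\leq R,\]
where the $h_i,h_i'$ are independent with law $\kappa$. Given these elements and $g_1$, there are at most $M_0^{2W}$ chains. If there is one, then $h=h_1h_1'^{-1}\cdots h_Wh_W'^{-1}$ moves $g_1o$ by at most $2WR$. The law of $h$ is $\mu$. Therefore
\[\|\Phi_n\|_{S_{2W}}^{2W}\leq M_0^{2W}\int\#\{g\in B_n:d(hgo,go)\leq2WR\}\,d\mu(h)\leq C\int\prod_{j\leq m}\prod_{v\in S_j}D_{n+1}(h^{(j)}_v)\,d\mu(h).\]
In the last step we replaced each point $go$ by a unit ball, and $D_{n+1}$ is defined with $2WR+2$ in place of $R$. H\"older's inequality separates the $m$ values of $j$. Each marginal of $\mu$ has a bounded density, so Lemma \ref{count} gives
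\begin{equation}\label{schatten}
\|\Phi_n\|_{S_{2W}}^{2W}\leq C(n+1)^{3|S|}.
\end{equation}

Now regard $T^{2N}$ as a matrix on $\ell^2(\Theta)$. It is an average of matrices $(y(g)\overline{y(\gamma)})_{g,\gamma}$, where $y$ is a product of $2N$ of the contractions $y_i$. Hence $\|T^{2N}\|_{S_1}\leq1$. By Lemma \ref{stabilizer},
\[\|T^{2N}\|_{S_2}=\|T^{2N}\|_{\ell^2(\Lambda)}\leq4^{-N}.\]
If $q$ is the exponent conjugate to $2W$, interpolation gives $\|T^{2N}\|_{S_q}\leq4^{-N/W}$. On the support of $T^{2N}$, both $d(o,go)$ and $d(o,\gamma o)$ are at most $n=C_TN$. Consequently,
\[\|\tilde\pi(T)^N\iota\xi\|^2=\sum_{g,\gamma\in B_n}T^{2N}(g,\gamma)\Phi(g,\gamma)\leq4^{-N/W}\|\Phi_n\|_{S_{2W}}.\]
By \eqref{schatten} the last factor grows polynomially in $N$. This proves \eqref{goal}.
\end{proof}

\begin{thm}\label{gap}
Let $(T_n)$ be a sequence of admissible elements. If $\xi\in\sH$ and $\pi(T_n)\xi\to\xi$, then $\xi=0$.
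\end{thm}

\begin{proof}
The hypothesis passes to the projection of $\xi$ on any closed $\Lambda$-invariant subspace. So suppose that $0\neq\xi\in\sH_{\mathbf s}$. Choose $n$ with $\|\pi(T_n)\xi-\xi\|<\|\xi\|/4$. Then $\eta=1_{[3/4,1]}(\pi(T_n))\xi$ is nonzero, and $\langle\eta,\xi\rangle=\|\eta\|^2$. For sufficiently large compact sets $\Omega_j\subseteq L_j$, the vector $\mathsf P(\prod_j\Omega_j)\eta$ is not orthogonal to $\xi$. By Proposition \ref{nonconc} it is $\alpha$-regular for some $\alpha>0$. Hence the projection $\xi'$ of $\xi$ on $\sH^\alpha_{\mathbf s}$ is nonzero. But $\pi(T_l)\xi'\to\xi'$ as $l\to\infty$, contrary to Proposition \ref{top}.
\end{proof}

\section{Solidity and Strong Solidity Results}

\subsection{Popa's intertwining and algebraic subgroups}
We use Popa's criterion in the following form.

\begin{thm}[{\cite[Theorem 2.1 and Corollary 2.3]{Po06}}]\label{popa}
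Let $\sP\subseteq p\sM p$ and $\sB\subseteq\sM$ be von Neumann subalgebras. Write $\sP\prec\sB$ if there is no sequence $u_n\in\sU(\sP)$ with $\|E_\sB(xu_ny)\|_2\to0$ for all $x,y\in\sM$. In that case there are $l\geq1$, a nonzero projection $q\in M_l(\C)\otimes\sB$, and a normal unital $*$-homomorphism $\sP\to q(M_l(\C)\otimes\sB)q$.
\end{thm}

Let $\sY$ be a countable $\Gamma$-set. A \emph{central functional for $\sP$ over $\sY$} is a nonzero positive functional $\varphi$ on $\ell^\infty(\sY)\rtimes\Gamma$ that is $\sP$-central, is normal on $\sM$, and satisfies $\varphi(1-p)=0$. A second filtration, this time by algebraic subgroups, turns such functionals into intertwiners.

\begin{prop}\label{hull}
Suppose that $\sP$ has no amenable direct summand and has a central functional over $\sX$. Then $\sP\prec L(\Gamma_{\bH'})$ for a proper $\Q$-subgroup $\bH'$.
\end{prop}

\begin{proof}
For a point $y$ of a $\Gamma$-set, let $\bH_y$ be the identity component of the Zariski closure of the image of its stabilizer. Choose a central functional $\varphi$ over a set $\sY$ for which $l=\max_y\dim\bH_y$ is as small as possible. Then $l<\dim\bH$. If $l=0$, then $\ell^\infty(\sY)\rtimes\Gamma$ is of type I, and $\varphi$ yields an amenable summand of $\sP$. So $l>0$. By minimality, $\varphi$ vanishes on the invariant subset where $\dim\bH_y<l$, and we discard that subset.

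The density of $\varphi|_\sM$ is affiliated with $\sP'\cap p\sM p$. Multiplying $\varphi$ on both sides by a bounded function of this density, we may assume that $\varphi|_\sM=\tau(q\,\cdot)$ for a nonzero projection $q\in\sP'\cap p\sM p$. For a connected $\Q$-subgroup $\bH_0$, let $e_{\bH_0}\in\ell^\infty(\sY)$ be the indicator of $\{y:\bH_y=\bH_0\}$.

\smallskip
\noindent\textbf{Case (1):} $\varphi(e)>0$ for some $e=e_{\bH_0}$.

Let $\bH'$ be the normalizer of $\bH_0$. It is proper, since $\bH$ is $\Q$-simple. With $\sB=L(\Gamma_{\bH'})$ we have $exe=E_\sB(x)e$ for $x\in\sM$. Suppose that $\sP\not\prec\sB$. For every $n$, choose $u_1,\dots,u_n\in\sU(\sP)$ with $\|E_\sB(u_i^*u_j)\|_2\leq1/n$ for $i\neq j$. The Cauchy--Schwarz inequality gives
\[\varphi(e)^2=\varphi\Big(\frac1n\sum_iu_ieu_i^*\Big)^2\leq\frac1{n^2}\sum_{i,j}\varphi\big(u_iE_\sB(u_i^*u_j)eu_j^*\big)\leq\frac2n.\]
This is impossible for large $n$. So $\sP\prec\sB$.

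\smallskip
\noindent\textbf{Case (2):} $\varphi(e_{\bH_0})=0$ for every $\bH_0$.

Apply Day's convexity argument and the Powers--St\o rmer inequality, as in \cite[Theorem 2.1]{OP10}. We obtain a net of positive vectors
\[\eta_a\in L^2(\ell^\infty(\sY)\rtimes\Gamma)=\ell^2(\sY)\otimes\ell^2(\Gamma)\]
that is asymptotically $\sP$-central, whose vector functionals tend weak$^*$ to $\varphi$, and whose densities $h_a$ on $\sM$ tend to $q$ in $L^1(\sM)$. Multiplying $\eta_a$ on both sides by $\max(h_a,1)^{-1/2}$, we may also assume $h_a\leq1$.

The Connes tensor product of two copies of this bimodule is $\ell^2(\sY\times\sY)\otimes\ell^2(\Gamma)$, through the map $(\delta_y\otimes\delta_g)\otimes_\sM\eta\mapsto\delta_y\otimes u_g\eta$. Since $h_a\leq1$, tensoring with $\eta_a$ on either side is a contraction. So the vectors $\zeta_{a,b}=\eta_a\otimes_\sM\eta_b$ are asymptotically $\sP$-central and satisfy $\|x\zeta_{a,b}\|\leq\|x\eta_a\|$ for $x\in\sM$. Moreover, $\|\zeta_{a,b}\|^2=\tau(h_ah_b)\to\tau(q)$.

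Let $D=\{(y,y'):\bH_y=\bH_{y'}\}$. By the assumption of this case,
\[\|1_D(\delta_y\otimes u_g\eta_b)\|=\|e_{g^{-1}\bH_yg}\,\eta_b\|\longrightarrow0.\]
Approximating $\eta_a$ by finitely supported vectors, we get $\lim_b\|1_D\zeta_{a,b}\|=0$ for each $a$. An iterated limit of the vector functionals of $\zeta_{a,b}$ is therefore a central functional over $(\sY\times\sY)\setminus D$. Distinct connected groups of dimension $l$ meet in dimension less than $l$. This contradicts minimality, so Case (2) does not occur.
\end{proof}

\subsection{Construction of admissible elements}
The next lemma is a relative version of Haagerup's criterion for amenability \cite{Ha85}.

\begin{lemma}\label{construct}
Let $\sG<\sU(p\sM p)$ generate $\sP$, and suppose that $\sP$ has no central functional over $\sX$. Then for every $\varepsilon>0$ there is a finite family of contractions $x_i\in\C[\Gamma]$, closed under adjoints and with relative gap $1/2$, such that $\|x_i-u_i\|_2<\varepsilon$ for some $u_i\in\sG$.
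\end{lemma}

\begin{proof}
Let $\mathscr S$ be the weak$^*$ compact convex set of $\Ad(\sG)$-invariant states on $p\sN p$. Each of them is singular on $p\sM p$. Indeed, cut it by the projection in $(p\sM p)^{**}$ that supports the normal functionals. The result is $\sG$-invariant and normal on $p\sM p$. By the Cauchy--Schwarz inequality it is $\sP$-central, so it is zero.

A singular state vanishes on projections arbitrarily close to $p$ in $\|\cdot\|_2$. By the minimax theorem there is $e\in\sM$ with $0\leq e\leq p$, $\|p-e\|_2\leq\varepsilon/4$, and $\varphi(e)<1/256$ for all $\varphi\in\mathscr S$. If $\mathscr S$ is empty, take $e=p$.

We claim that for some finite family $(u_i)$ in $\sG$, the operator $\zeta\mapsto e\,\Av_i\,u_i\zeta u_i^*$ on $L^2(p\sN p)$ has norm at most $1/16$. Suppose not. For a finite symmetric $F\subseteq\sG$, let $Q_F=\frac12(1+\Av_{u\in F}\Ad u)$, a positive contraction on $L^2(p\sN p)$. For every $N$ there is a unit vector $\zeta$ with $\|eQ_F^N\zeta\|>1/16$. Since $\|(1-Q_F)Q_F^N\|\leq1/N$, the vectors $Q_F^N\zeta$ are asymptotically $F$-invariant. A limit of their normalized vector states, as $N$ and then $F$ increase, gives $\varphi\in\mathscr S$ with $\varphi(e^2)\geq1/256$. This contradiction proves the claim.

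Put $z_i=eu_ie$. Then $\|z_i-u_i\|_2\leq\varepsilon/2$, and the operator $\zeta\mapsto\Av_i\,z_i\zeta z_i^*$ has norm at most $1/16$ on $L^2(\sN)$. Let $\sigma$ and $c_i$ be as in the definition of relative gap. Let $\xi,\xi'$ be unit vectors, with densities $h,h'\in L^1(\sN,\Tr)$. Identify their cyclic subspaces with those of $h^{1/2}$ and $h'^{1/2}$ in $L^2(\sN)$. The compression of $c_i$ then becomes right multiplication by a contraction in $\sN$. By H\"older's inequality,
\[|\langle\sigma(z_i)c_i\xi,\xi'\rangle|^2\leq\|h'^{1/2}z_ih^{1/2}\|_1^2\leq\|h'^{1/4}z_ih^{1/4}\|_2^2=\Tr(h'^{1/2}z_ih^{1/2}z_i^*).\]
The average of the right side is at most $1/16$. So $(z_i)$ has relative gap $1/4$.

Applying the multiplier of a normalized positive definite function preserves this property. To see this, let $\varpi$ be its GNS representation. By Fell absorption, $fu_g\mapsto\varpi(g)\otimes\sigma(fu_g)$ defines a normal representation of $\sN$, and it commutes with $1\otimes c_i$. Compressing by the cyclic vector of $\varpi$ gives the assertion.

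By Lemma \ref{multipliers}, we may thus move the $z_i$ into $C^*_r(\Gamma)$ with an arbitrarily small error in $\|\cdot\|_2$. Approximating in norm by contractions from $\C[\Gamma]$ gives a family with relative gap $1/2$. The family of adjoints has the same relative gap, and we add it.
\end{proof}

\subsection{Proofs of the main results}
Call $(\sA,\sG)$ a \emph{bad pair} in a nonzero corner of $\sM$ if $\sA$ is a diffuse amenable subalgebra of this corner, $\sG$ is a group of unitaries of this corner, $\sG''$ has no amenable direct summand, and one of the following holds:
\begin{enumerate}
\item[(a)] $\sG$ commutes with $\sA$;
\item[(b)] $\sG$ normalizes $\sA$, and every $X_v$ is real.
\end{enumerate}
The next statement contains Theorem \ref{local}.

\begin{thm}\label{tech}
Let $\Gamma$ be as in Subsection \ref{setting}, and let $(\sA,\sG)$ be a bad pair in $p\sM p$. Then $\sG''\prec L(\Gamma_{\bH'})$ for a proper $\Q$-subgroup $\bH'<\bH$.
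\end{thm}

\begin{proof}
Suppose not. By Proposition \ref{hull}, Lemma \ref{construct} applies. Let $T_n$ be the admissible element obtained from it for $\varepsilon=1/n$, with $m=1$ in case (a) and $m=2$ in case (b).

In case (a), a weakly null sequence of unitaries $a_l\in\sA$ defines a nonzero vector $\xi\in\sH$. Since $u_ia_lu_i^*=a_l$, we have $\|\pi(T_n)\xi-\xi\|\leq2/n$. This contradicts Theorem \ref{gap}.

In case (b) we use weak compactness. The algebra $p\sM p$ has the complete metric approximation property. So \cite[Proposition 3.2 and Theorem 3.5]{OP10} provide a net of positive unit vectors $\eta_l\in L^2(\sA\,\bar\otimes\,\bar\sA)\subseteq\ell^2(\Gamma\times\Gamma)$ with
\[\|(a\otimes\bar a)\eta_l-\eta_l\|\to0\quad(a\in\sU(\sA)),\qquad\|[u\otimes\bar u,\eta_l]\|\to0\quad(u\in\sG).\]
Moreover, on each tensor factor, acting on the left or on the right, $\eta_l$ induces the state $\tau(p\,\cdot)/\tau(p)$.

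Let $\xi$ be the class of this net along a cofinal ultrafilter. The state $y\mapsto\lim_l\langle(y\otimes1)\eta_l,\eta_l\rangle$ on $\mathbb B(\ell^2\Gamma)$ is invariant under conjugation by $\sU(\sA)$. As $\sA$ is diffuse, suitable averages of such conjugates of a rank one projection have arbitrarily small norm. So the state vanishes on compact operators. The same holds in the second coordinate, and hence $\xi\in\sH$.

Replace the four occurrences of $x_i$ in $(x_i\otimes\bar x_i)\eta_l(x_i\otimes\bar x_i)^*$ by $u_i$, one at a time. This gives $\|\pi(T_n)\xi-\xi\|\leq4\tau(p)^{-1/2}/n$, again contradicting Theorem \ref{gap}.
\end{proof}

\begin{prop}\label{induction}
Let $\bH$ be as in Subsection \ref{setting}, and let $\Gamma<\bH(\Q)\cap\bH(\R)^\circ$ be an arithmetic subgroup that does not contain $\Z\times\F_2$. Then no corner of any $M_n(\C)\otimes L(\Gamma)$ has a bad pair $(\sA,\sG)$ with $\sA\subseteq\sG''$.
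\end{prop}

\begin{proof}
We argue by induction on $\dim\bH$. The algebra $M_n(\C)\otimes L(\Gamma)$ is a corner of $L(F\times\Gamma)$ for a finite group $F$, so Theorem \ref{tech} applies to such a pair. By Theorem \ref{popa}, there is a normal unital homomorphism from $\sG''$ to a nonzero corner of a matrix algebra over $L(\Gamma')$, where $\Gamma'=\Gamma\cap\bH'$ and $\bH'$ is proper. The image of $\sA$ is diffuse, and the image of $\sG''$ has no amenable summand. In particular $\Gamma'$ is nonamenable.

A group algebra embeds in a matrix algebra over the algebra of any finite index subgroup. We may therefore pass freely to finite index subgroups of $\Gamma'$. After shrinking $\bH'$, we may assume that it is connected and that $\Gamma'$ is arithmetic and Zariski dense in it.

The group $\bH'$ is reductive. Indeed, $\bH(\Q)\cap\bH(\R)^\circ$ projects injectively to every $G_v$. A nontrivial unipotent radical would thus give a nontrivial unipotent subgroup of each $G_v$, normalized by $\Gamma'$. Such a subgroup fixes exactly one point of $\partial X_v$. Then $\Gamma'$ would be discrete in the product of a compact group and minimal parabolic subgroups, and hence amenable.

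So $\bH'$ is an almost direct product of a central torus and almost $\Q$-simple groups. The group $\Gamma'$ is commensurable with the product of its intersections with these factors \cite{Bo69}. By Zariski density, its intersection with each nontrivial factor is an infinite arithmetic group, so it has an element of infinite order. One of the intersections is nonamenable and contains $\F_2$, by the Tits alternative. A second nontrivial factor would give $\Z\times\F_2<\Gamma$. Hence $\bH'$ is almost $\Q$-simple.

A torsion-free finite index subgroup of $\Gamma'$ embeds as an arithmetic subgroup of the adjoint group $\bH''$ of $\bH'$, and we may take it inside $\bH''(\R)^\circ$. Each noncompact simple factor of $\bH''(\R)^\circ$ embeds locally in some $G_v$, so its symmetric space is a totally geodesic subspace of $X_v$. This subspace is real or complex hyperbolic, and it is real if $X_v$ is. Thus $\bH''$ is again as in Subsection \ref{setting}, and the image of $(\sA,\sG)$ is a bad pair for it. Since $\dim\bH''<\dim\bH$, this contradicts the inductive hypothesis.
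\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Strong solidity implies solidity, and solidity excludes $\Z\times\F_2$. Conversely, assume that $\Gamma$ does not contain $\Z\times\F_2$. The case $k=1$ is contained in \cite{Si11}, so let $k\geq2$. A reducible lattice contains $\F_2\times\F_2$, so $\Gamma$ is irreducible. By Margulis' arithmeticity theorem \cite{Ma91}, a finite index subgroup $\Gamma_0$ satisfies the hypotheses of Proposition \ref{induction}. We have $L(\Gamma)\subseteq M_n(\C)\otimes L(\Gamma_0)$ for $n=[\Gamma:\Gamma_0]$.

If $L(\Gamma)$ is not solid, there is a diffuse abelian $\sA$ with nonamenable relative commutant; let $\sG$ be the unitary group of that commutant. If every $X_v$ is real and $L(\Gamma)$ is not strongly solid, there is a diffuse amenable $\sA$ whose normalizer $\sG$ generates a nonamenable algebra. In both cases $\sA\subseteq\sG''$. Choose a nonzero central projection $z\in\sG''$ such that $\sG''z$ has no amenable direct summand. Then $(\sA z,\sG z)$ contradicts Proposition \ref{induction}.
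\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
An irreducible lattice projects injectively to each factor. Nontrivial elements of $\mathrm{PSL}_2(\C)$ have virtually abelian centralizers, which settles the first assertion.

Let $\Gamma<\mathrm{PU}(2,1)^k$ be irreducible, and suppose that $z\in\Gamma\setminus\{1\}$ centralizes a copy of $\F_2$. The centralizer of each $z_v$ in $\mathrm{PGL}_3(\C)$ is not virtually solvable. So a lift of $z_v$ to $\mathrm U(2,1)$ is diagonalizable, with eigenvalues $a,a,b$ and $a\neq b$. The spectrum, with multiplicities, is invariant under $x\mapsto1/\bar x$, so $|a|=|b|=1$. Thus $z$ generates a relatively compact subgroup of $\mathrm{PU}(2,1)^k$, and it has finite order by discreteness. Hence $\Gamma$ does not contain $\Z\times\F_2$.
\end{proof}

\noindent\textbf{Remarks.} Two parts of Problem \ref{prob} are not settled here. Quaternionic and octonionic hyperbolic factors are excluded by Lemma \ref{multipliers}. Strong solidity with complex hyperbolic factors is excluded by Lemma \ref{count}, because their ideal triangles are not all congruent. We also make no claim about lattices with non-archimedean factors.

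\end{document}
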